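\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbO}{{\mathbb O}}
\newcommand{\tO}{\widetilde{\mathbb O}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frx}{{\mathfrak x}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
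\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\an}{{\rm an}}
\newcommand{\dR}{{\rm dR}}

\begin{document}

\title[Finite length of Banach representations]{Finite length of $p$-adic Banach representations with infinitesimal character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group with Lie algebra $\frg$, and let $\Pi$ be an admissible $p$-adic Banach representation of $G$. We prove that the locally analytic vectors of $\Pi$ have finite length if and only if the centre of $U(\frg)$ acts on them through a finite dimensional algebra. In particular, an admissible Banach representation with an infinitesimal character has finite length. This $p$-adic form of Harish-Chandra's finiteness theorem answers a question of Dospinescu, Pa\v sk\=unas and Schraen for all $G$ and all $p$. It applies to the candidates for the $p$-adic local Langlands correspondence for $\GL_n$.
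\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a prime $p$ and a connected reductive group $\bG$ over $\Qp$. Put $G=\bG(\Qp)$, let $\frg$ be its Lie algebra and let $Z(\frg)$ be the centre of $U(\frg)$. By restriction of scalars this covers all reductive groups over finite extensions $F$ of $\Qp$. Representations have coefficients in a finite extension $K$ of $\Qp$, and $\Pi^\an$ denotes the space of locally $\Qp$-analytic vectors in a Banach representation $\Pi$.

\vskip8pt

By a theorem of Harish-Chandra, an admissible representation of a real reductive group has finite length as soon as it has an infinitesimal character. G. Dospinescu, V. Pa\v sk\=unas and B. Schraen have asked whether the same holds for admissible Banach representations $\Pi$ of $G$, the infinitesimal character being that of $\Pi^\an$ (\cite{DPS1}, 1.2). The question is basic for the $p$-adic Langlands programme. Many representations cut out of completed cohomology are known to be admissible and to have an infinitesimal character, while little else is known about their structure.

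\vskip8pt

The existing answers concern forms of $\GL_2$. For representations with a central character, \cite{DPS2} treats unitary representations of $\GL_2(\Qp)$, and the quaternion units over $\Qp$ when the infinitesimal character is not algebraic. Building on a dimension estimate of R. Sorgdrager (\cite{Sor}), P. Ding recently proved that $\Pi$ and $\Pi^\an$ have finite length for $\GL_2(F)$ and its inner form, if $p>2$ or $F=\Qp$ (\cite{Ding}). Related results modulo $p$, again for $\GL_2(F)$, are in \cite{BHHMS} and \cite{DLLM}. The main difficulty is that multiplicities only count the constituents of maximal dimension. For compact open subgroups such as $\GL_2(\Zp)$ the statement is in fact false (\cite{DPS1}, 1.2).

\vskip8pt

In this paper we answer the question in general. Our main result (Thm. \ref{main}) says that {\it $\Pi^\an$ has finite length if and only if it is killed by an ideal of finite codimension in $Z(\frg)$, and that $\Pi$ then has finite length too}. There is no condition on $\bG$, on $p$ or on the infinitesimal character, and $\Pi$ need not be unitary.

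\vskip8pt

Our starting point is the way in which T. Schmidt, using a lemma of Schraen, proves that the category $\hat\cO$ over the Arens-Michael envelope $\hat U(\frg)$ is artinian and noetherian (\cite{Sch}, 4.3). The point there is that a single Banach completion of $U(\frg)$ detects all nonzero objects. We follow this pattern with the affinoid enveloping algebras $U_n$ whose limit is $\hat U(\frg)$. We show that the dual of $\Pi^\an$ becomes of finite length over $U_n$ for large $n$ (Thm. \ref{level}), and that a single $n$ detects all its nonzero $G$-subquotients (Thm. \ref{depth}).

\vskip8pt

No highest weights are available here, and we replace them by a microlocal invariant. As $n$ grows, the operators $\exp(p^n\frx)$, $\frx\in\frg$, commute more and more closely on $U_n$-modules. Their approximate joint eigenvalues are characters of the additive group $\frg$, that is, Higgs fields on the trivial $\bG$-bundle over the Fargues-Fontaine curve. For a Banach representation with infinitesimal character these Higgs fields are nilpotent (section 2). The nilpotent Higgs fields form an isotropic space (section 3), which gives finite length at each level. If no level detected all subquotients, we would obtain a nonempty closed set of Higgs fields staying away from the origin. We show that such a set propagates along paths in its top stratum, and we construct a path which joins a Higgs field $\phi$ to $p^2\phi$ up to conjugation by $G$. This yields a contradiction (section 4).

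\vskip8pt

Several ideas come from earlier work. The use of the infinitesimal character at many radii, compared through reduction modulo $p$, is due to Sorgdrager. The isotropy argument is modelled on the classical theory of the global nilpotent cone (\cite{Lau}, \cite{BD}, \cite{Gin}). Our tangent spaces are suggested by the Jacobian criterion of \cite{FS}. Higgs bundles on the Fargues-Fontaine curve are studied for their own sake in \cite{Fong}. The paths are akin to the connectedness theorem of \cite{GL}, and the continuity of the support is a variant of Newburgh's theorem on totally disconnected spectra (\cite{New}).

\vskip8pt

An appendix contains two auxiliary results, one on $B_\dR$ and one on affinoid localisation.

\section{Coadmissible modules and Higgs fields}

Until subsection \ref{sectmain} we fix an admissible Banach representation $\Pi$ of $G$ such that $\Pi^\an$ is killed by an ideal of finite codimension in $Z(\frg)$. A finite extension of $K$ is harmless for our purposes. So we assume that $\bG$ splits over $K$ and that the finitely many characters of $Z(\frg)$ which occur come from $K$-rational weights. Let $o$ be the ring of integers of $K$ and $\kappa$ its residue field. We normalise $|p|=p^{-1}$.

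\subsection{Affinoid enveloping algebras}

Let $\bG_0$ be a Chevalley model over $o$ of the adjoint group of $\bG_K$. Let $\frg_o\subset\frg_K$ be the sum of ${\rm Lie}\,\bG_0$ and a lattice in the centre. Put $L=p^a(\frg\cap\frg_o)$, with $a\geq2$ so large that $H=\exp L$ is a uniform open subgroup of $G$, and put $H_n=\exp(p^nL)$. Let $U_n^\circ$ be the $p$-adic completion of $U(p^n\frg_o)$ and $U_n=U_n^\circ[1/p]$. The map $h\mapsto\exp(\log h)$ extends to a homomorphism from the distribution algebra $D(H_n,K)$ to $U_n$.

By a {\it coadmissible $G$-module} we mean the strong dual $N$ of an admissible locally analytic representation of $G$ (\cite{ST}). We put
$$N_n=U_n\otimes_{D(H_n,K)}N.$$

\begin{prop}\label{FSt}
For all $n$ beyond a bound independent of $N$, the module $N_n$ is finitely generated over $U_n$ and carries a compatible $H$-action, the map $N\to N_n$ has dense image, and the functor $N\mapsto N_n$ is exact. Moreover $N=\varprojlim N_n$.
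\end{prop}
\begin{proof}
The crossed products $U_n\rtimes_{H_n}H$ form a Fr\'echet-Stein presentation of $D(H,K)$ (\cite{Ard}, 6.2 and Thm. 6.5.1). Now use \cite{ST}, \S3.
\end{proof}

We only consider such $n$. The {\it depth} of $N\neq0$ is the least $n$ with $N_n\neq0$.

Let $M$ be the continuous dual of $\Pi$ and $M^\circ\subset M$ a finitely generated $o[[H]]$-lattice. The dual of $\Pi^\an$ is $M^\an=D(H,K)\otimes_{o[[H]]}M^\circ$ (\cite{ST}, Thm. 7.1). We write $M_n=(M^\an)_n$ and norm this space by the $U_n^\circ$-lattice $M_n^\circ$ generated by $M^\circ$. A {\it subquotient} will always be a subquotient $N$ of the coadmissible $G$-module $M^\an$. By exactness, $N_n$ inherits a finitely generated $H$-stable $U_n^\circ$-lattice $N_n^\circ$.

\subsection{Characters and the Fargues-Fontaine curve}\label{sectFF}

Let $K'$ be the completion of $K(\tau_1,\tau_2,\dots)$ for the Gauss norm. It is discretely valued, with integers $o'$ and residue field $\kappa'$. Fix an algebraically closed, spherically complete extension $\Omega$ of $K'$ with value group $\mathbb R_{>0}$ whose residue field has cardinality greater than the continuum. Automorphisms of $\Omega$ are understood to be isometric.

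A subfield of $\Omega$ is {\it small} if it is complete and has at most the cardinality of the continuum. Every valued extension of a small subfield with this bound on its cardinality embeds into $\Omega$. Every isometric embedding of a small subfield into $\Omega$ extends to an automorphism, by Kaplansky's uniqueness theorem for maximal immediate extensions. With the theorem of Ax-Sen-Tate it follows that a small subfield $F$ is the fixed field of $\Aut(\Omega/F)$. The letter $C$ always denotes a small algebraically closed subfield.

\vskip8pt

We recall some facts from \cite{FF}. Let $B$ be the Fr\'echet period ring of the tilt $\Omega^\flat$, with its map $\theta:B\to\Omega$. We use the multiplicative norm on $B$ given by $|\sum p^i[x_i]|=\max p^{-i}|x_i|$. Put $B_d=B^{\varphi=p^d}$. Then $B_0=\Qp$, and for $d\geq1$ every element of $B_d$ is a product of $d$ elements of $B_1$.

The curve $X={\rm Proj}\bigoplus B_d$ is a Dedekind scheme with ${\rm Pic}\,X=\bbZ$ and $H^0(X,\cO(d))=B_d$. Its closed points have degree one, and $\theta$ is the evaluation at a point $\infty$. Vector bundles have Harder-Narasimhan filtrations compatible with tensor products. We write $\cE^{>0}$ for the part of positive slope of $\cE$. If $\cE^{>0}=0$, then $H^0(X,\cE)$ has finite dimension over $\Qp$.

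A closed point $x$ of the curve $X_C$ attached to $C$ has a unique point of $X$ above it, again called $x$. Its residue field $\Omega_x\supset C_x$ is an untilt of $\Omega^\flat$. Its completed local ring is $B^+_{\dR,x}=B^+_\dR(\Omega_x)$, with valuation $v_x$. Tilting identifies $\Aut(\Omega/C)$ with $\Aut(\Omega_x/C_x)$ and transports the above properties of $\Omega$ to the extension $\Omega_x/C_x$.

\vskip8pt

The map $\epsilon\mapsto\log[\epsilon]$ is an isomorphism from $1+\frm_{\Omega^\flat}$ onto $B_1$. Writing $\epsilon$ as an Artin-Hasse exponential one finds
\begin{equation}\label{lognorm}
|\log[\epsilon]|=\max_{i\in\bbZ}\,p^i|\epsilon-1|^{p^i}.
\end{equation}
A {\it Higgs field} is an element $\phi\in\frg^*\otimes_\Qp B_1$. Higgs fields correspond bijectively to continuous characters $\chi:\frg\to1+\frm_\Omega$ by
$$\phi(\frx)=\log[\chi^\flat(\frx)],\qquad \chi^\flat(\frx)=(\chi(p^{-i}\frx))_{i\geq0}.$$
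Then $\theta(\phi)=\log\chi$. We call $\phi$ {\it nilpotent} if $f(\phi)=0$ in $B$ for all homogeneous $f\in S(\frg)^{\bG}$ of positive degree.

Let $\Zp[\frg]$ be the group ring of the abstract additive group $\frg$, with basis $e^\frx$. As $\mathbb F_p[\frg]$ is perfect, the $p$-adic completion of $\Zp[\frg]$ is the ring of Witt vectors of $\mathbb F_p[\frg]$. So every $a\in\Qp[\frg]$ has a Teichm\"uller expansion $\sum p^i[a_i]$. Let $\tilde\chi:\Qp[\frg]\to B$ send $e^\frx$ to $[\chi^\flat(\frx)]$. By functoriality of Witt vectors,
\begin{equation}\label{gauss}
|\tilde\chi(a)|=\max_i\,p^{-i}|\chi([a_i])|.
\end{equation}
Put $l_k(\frx)=p^{-k}(e^{p^k\frx}-1)$. Then $\tilde\chi(l_k(\frx))$ tends to $\phi(\frx)$, uniformly on bounded sets of Higgs fields.

\vskip8pt

The {\it coordinates} of a point of $\Omega^a\times B_1^b$ are its entries in $\Omega$ and the components $\epsilon^{(i)}\in\Omega$ of its entries $\log[\epsilon]$. The point is {\it defined over $C$} if its coordinates lie in $C$. We always give such a set the coarsest topology for which $|P|$ is continuous for every polynomial $P$ over $K'$ in the coordinates. Its Hausdorff quotient is the set of orbits under $\Aut(\Omega/K')$ with the Berkovich topology. Compact sets are not required to be Hausdorff. Note that the topology on a set of pairs is finer than the product topology.

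\begin{lemma}\label{limits}
\begin{itemize}
\item[(i)] The norm of a $\Qp$-polynomial in the entries from $B_1$ is a continuous function. Closed bounded sets are compact. Projections which forget factors $\Omega$ are open.
\item[(ii)] Consider a bounded net of tuples with entries in $\Omega$ and in given spaces $B_d$. Some subnet has a limit tuple in the following sense. The norms of all $\Qp$-polynomials in the entries from $B$ converge to those of the limit. So do the absolute values of all $K'$-polynomials in the images of these entries under $\theta$ and the entries from $\Omega$. If a part of the tuple converges to a given point of $\Omega^a\times B_1^b$, the limit can be chosen to extend this point.
\end{itemize}
\end{lemma}
\begin{proof}
Continuity follows from (\ref{gauss}), with $\Qp^b$ in place of $\frg$, and the approximation by the $l_k$. By (\ref{lognorm}), closed bounded sets correspond to closed subsets of projective limits of closed Berkovich polydiscs. Projections between Berkovich affine spaces are open. This gives (i). For (ii), write each entry of positive degree as a product of elements of $B_1$. Since the norm is multiplicative, these can be kept bounded by moving powers of $p$ between them. Apply (i) to the factors, and local compactness of $\Qp$ to the entries of degree zero. Finally adjust the limit by an automorphism of $\Omega$.
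\end{proof}

\subsection{The infinitesimal character}

For $a=\sum a_\frx e^\frx\in\Qp[\frg]$ and large $n$ put $q_n(a)=\sum a_\frx\exp(p^n\frx)\in\Qp[H]$. Using the operator norm on $M_n$ we define
$$\|a\|_M=\limsup_n\|q_n(a)\|_{M_n}.$$

Let $b_i=h_i-1$ for an ordered basis $(h_i)$ of $H$, and let $r_n=p^{-1/p^n}$. For the norm $\|\sum c_\alpha b^\alpha\|_{r_n}=\sup|c_\alpha|r_n^{|\alpha|}$, the graded ring of $\Zp[[H]]$ is a polynomial ring over $\mathbb F_p$ in the symbols of $p$ and of the $b_i$ (\cite{ST}, \S4). Choose generators $m_1,\dots,m_s$ of $M^\circ$ over $\Zp[[H]]$. Among the $b^\alpha m_i$ choose a family $(v_\sigma)$ whose symbols form a basis of the graded module of $\bar M=M^\circ/pM^\circ$ for the adic filtration. Write $|\sigma|=|\alpha|$. As $M^\circ$ is compact and $p$-torsion free, $M^\circ=\prod_\sigma\Zp v_\sigma$. Put
$$\|\textstyle\sum c_\sigma v_\sigma\|_{r_n}=\sup|c_\sigma|r_n^{|\sigma|},$$
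and give $\bar M$ the quotient norm. The next lemma is a form of \cite{Sor}, Prop. 5.1.

\begin{lemma}\label{groebner}
There is $n_1$ such that $\|\nu v\|_{r_n}\leq\|\nu\|_{r_n}\|v\|_{r_n}$ for all $n\geq n_1$, $\nu\in\Zp[[H]]$ and $v\in M^\circ$.
\end{lemma}
\begin{proof}
Choose finitely many relations between the $m_i$ such that the symbols of their reductions generate the graded module of relations of $\bar M$. For large $n$, the $r_n$-symbol of each of them equals the symbol of its reduction. Hence, for the quotient norm from $\Zp[[H]]^s$, the graded module of $M^\circ$ is spanned by the classes of the $p^iv_\sigma$. By successive approximation, every $v$ has an expansion $\sum c_\sigma v_\sigma$ with $\sup|c_\sigma|r_n^{|\sigma|}$ at most the quotient norm of $v$. The expansion is unique, so $\|\cdot\|_{r_n}$ is the quotient norm.
\end{proof}

\begin{prop}\label{nilpotent}
Let $\chi:\frg\to1+\frm_\Omega$ be a continuous character with $|\chi(a)|\leq\|a\|_M$ for all $a\in\Qp[\frg]$. Then its Higgs field $\phi$ is nilpotent.
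\end{prop}
\begin{proof}
Let $\|a\|_1$, for $a\in\Zp[\frg]$, and $\|\bar a\|_0$, for $\bar a\in\mathbb F_p[\frg]$, be the upper limits of the operator norms of $q_n(a)$ on $M^\circ$ and of $q_n(\bar a)$ on $\bar M$, taken with respect to $\|\cdot\|_{r_n}$. The elements $\exp(p^n\frx)\exp(p^n\frx')$ and $\exp(p^n(\frx+\frx'))$ differ by some $h\in H_{2n-O(1)}$, and $\|h-1\|_{r_n}\to0$. So both seminorms are submultiplicative. The first extends to the Witt vectors of $\mathbb F_p[\frg]$ with $p$ inverted. We have $q_n(\bar a^p)=q_{n+1}(\bar a)$, and $\|\cdot\|_{r_n}=\|\cdot\|_{r_{n+1}}^p$ on $\bar M$. Hence $\|\bar a^p\|_0=\|\bar a\|_0^p$.

Let $\nu\in\Zp[[H]]$ and $\nu v_\sigma=\sum c_{\sigma\tau}v_\tau$. By Lem. \ref{groebner} we have $|c_{\sigma\tau}|r_{n_1}^{|\tau|-|\sigma|}\leq1$. Therefore
$$|c_{\sigma\tau}|r_n^{|\tau|-|\sigma|}\leq|c_{\sigma\tau}|^{1-p^{n_1-n}}.$$
Separating the unit entries from the others we get
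$$\|\bar a\|_0\leq\|a\|_1\leq\max(\|\bar a\|_0,p^{-1}).$$
Apply this to $[\bar a^{1/p^k}]$, raise to the power $p^k$ and let $k$ grow. This gives $\|[\bar a]\|_1=\|\bar a\|_0$. We claim that
\begin{equation}\label{witt}
\|\textstyle\sum p^i[a_i]\|_1=\max_ip^{-i}\|a_i\|_0.
\end{equation}
Only $\geq$ needs proof. Take the first index $i_0$ attaining the maximum. The earlier terms have smaller norm. The remaining sum is $p^{i_0}$ times a lift of $a_{i_0}$, so its norm is at least $p^{-i_0}\|a_{i_0}\|_0$.

Since $b_i^{p^n}\equiv h_i^{p^n}-1$ modulo $p$, we have $b_i^{p^n}M_n^\circ\subset pM_n^\circ$. Thus $\|v\|_{M_n}\leq p^{\dim G}\|v\|_{r_n}$ for $v\in M$. Moreover $q_n(a)$ commutes with $U_n^\circ$ up to operators of norm $O(p^{-n})$, and $M^\circ$ generates $M_n^\circ$. Hence $\|a\|_M\leq p^{\dim G}\|a\|_1$. Taking powers we obtain $|\chi(a)|\leq\|a\|_1$. By (\ref{gauss}) and (\ref{witt}) this improves to
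$$|\tilde\chi(a)|\leq\|a\|_1.$$

Let $f$ be a homogeneous invariant of positive degree, written as a polynomial in a basis $(\frx_i)$ of $L$. After replacing $f$ by a power, it is the symbol of some $\zeta\in Z(\frg)$ which kills $M^\an$. Then $\zeta$ kills the completion of $M$ for $\|\cdot\|_{r_n}$. In the norm $\|\cdot\|_{r_n}$, the elements $p^n\frx_i$ are bounded, $q_n(l_k(\frx_i))$ tends to $p^n\frx_i$ as $k\to\infty$ uniformly in $n$, and $f((p^n\frx_i)_i)-p^{n\deg f}\zeta$ tends to $0$ as $n\to\infty$. So $\|f((l_k(\frx_i))_i)\|_1\to0$. Applying $\tilde\chi$ gives $f(\phi)=0$.
\end{proof}

\section{Nilpotent Higgs fields}

This section is geometric and does not involve $\Pi$.

\subsection{Strata}\label{sectstrata}

Embed $\bG_0$ as a closed subgroup of a special linear group over $o$, and hence as a closed subscheme of a space of matrices $\bbA^\ell$. Let $W=T^*\bbA^\ell$, with coordinates $z=(u,\xi)$. Left multiplication gives a linear action of $\bG_K$ on $W$ with moment map $\mu:W\to\frg_K^*$. We write $\mu_\frx$ for its components. The group $\mathbb G_m$ acts on $W$ by scaling $\xi$.

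Fix a Borel subgroup $\mathbf B\subset\bG_0$ with Lie algebra $\frb$, and put $\cB=\bG_0/\mathbf B$. Let $\Lambda\subset W$ be defined by $u\in\bG_0$ and $\xi(u\frb)=0$. Restriction of covectors is a map $\Lambda\to T^*\cB$ compatible with Liouville forms and moment maps. Our basic space is
$$\Sigma=\{y=(\phi,z):\ \phi\text{ a nilpotent Higgs field},\ z\in\Lambda(\Omega),\ \mu(z)=\theta(\phi)\}.$$
It carries actions of $G$, of $\Aut(\Omega/K)$ and, by scaling, of $\Qp^\times$. We write $|y-y'|$ for the maximum of the norms of the entries of $y-y'$. For $j\geq0$ let $\Sigma_j\subset\Sigma$ be given by
$$|z|\leq p^j,\qquad|\chi(\frx)-1|\leq p^{-2}\ \text{ for }\frx\in p^{2j}L.$$
The sets $\Sigma_j$ are compact and their interiors cover $\Sigma$.

\vskip8pt

Let $y\in\Sigma$. At the generic point of $X$ the field $\phi$ lies in a geometric nilpotent orbit $\bbO$. This orbit is defined over $\Qp$, because $\Qp$ is algebraically closed in the function field of $X$. Let $\cP$ be the variety of parabolic subalgebras of the Jacobson-Morozov type of $\bbO$, with its Pl\"ucker embedding. Let $\tO$ be the Jacobson-Morozov resolution of $\overline\bbO$. It is the subbundle of $T^*\cP\subset\frg^*\times\cP$ whose fibres are the spaces $\frg_{\geq2}$, under the Killing form. The map $\tO\to\overline\bbO$ is an isomorphism over $\bbO$. The symplectic form of $T^*\cP$ restricts to a two-form $\omega$ on $\tO$, which has weight one under scaling and is nondegenerate on $\bbO$.

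The generic lift of $\phi$ to $\tO$ extends over $X$. Its component in $\cP$ is given by a {\it Pl\"ucker vector} $s$, with entries in some $B_d$ and without zeros. It is unique up to $\Qp^\times$. Evaluation at $\infty$ gives a point $(\theta(\phi),[\theta(s)],z)$ of $\tO\times_{\frg^*}\Lambda$. Cut this variety into smooth pieces $\Theta$ by taking successive singular loci. They are stable under $\bG_K\times\mathbb G_m$. A {\it stratum} $Y\subset\Sigma$ is the set of all $y$ with given $\bbO$, $d$ and $\Theta$.

We will use polynomial maps $\Phi$ on $\frg^*$ which are homogeneous, are defined over $\Qp$, and at each point of $\bbO$ take a value in the corresponding Pl\"ucker line. Finitely many such maps have no common zero on $\bbO$. To see this for $\bbO\neq0$, extend the Pl\"ucker line bundle on $\bbO/\mathbb G_m$ to a coherent subsheaf of the trivial bundle on the projective closure, and take a high twist. We have $\Phi(\phi)=gs$ with $g\in B_{\deg\Phi-d}$. In particular $d$ is bounded, and there are finitely many strata.

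\begin{lemma}\label{strata}
\begin{itemize}
\item[(i)] On each $\Theta$, the pull-backs of $\omega$ and of the symplectic form of $W$ agree.
\item[(ii)] Every nonempty subset $S\subset\Sigma$ meets some stratum in a nonempty open subset of $S$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Up to a sign in one factor, $T^*\cP\times_{\frg^*}T^*\cB$ is the union of the conormal bundles of the finitely many orbits in $\cP\times\cB$. So the two Liouville forms agree on a dense open subset of $\Theta$, hence everywhere.

(ii) Among the points of $S$ choose first $\bbO$ maximal for the closure order, then $d$ maximal, then $\Theta$ as early as possible in the sequence of singular loci. The conditions $\phi\in\overline\bbO$ are closed. Suppose that $y_i\to y$, where all these points have orbit $\bbO$ and the $y_i$ have degree $d$. Normalise their Pl\"ucker vectors by $p^{-1}<|s_i|\leq1$, and take a limit $s$ as in Lem. \ref{limits}. It is nonzero and generically spans the Pl\"ucker line of $y$. So $y$ has degree at most $d$. In case of equality $s$ has no zeros, and Zariski closed conditions over $K$ on the value at $\infty$ pass to the limit. The claim follows.
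\end{proof}

\subsection{Generic modifications}

A {\it generic tower} consists of fields $C=C_0\subset\dots\subset C_m$, points $x_\nu\in X_C$ and elements $\sigma_\nu\in(C_\nu)_{x_\nu}$ with the following property. The element $\sigma_\nu$ defines a point of type 2 over $(C_{\nu-1})_{x_\nu}$, and it generates $(C_\nu)_{x_\nu}$ over this field as a complete algebraically closed field. Let $\Gamma_\nu$ be the stabiliser of $\sigma_\nu$ in $\Aut(\Omega/C_{\nu-1})$. It preserves $C_\nu$.

Let $\cE$ be a vector bundle on $X$ defined over $C$, and let $\cE'$ be a vector bundle defined over $C_m$ with the same generic fibre. A subspace $E$ of this fibre is {\it $C_\nu$-rational} if it is stable under $\Aut(\Omega/C_\nu)$. Let $\deg'E$ be the degree of the corresponding subbundle of $\cE'$.

\begin{lemma}\label{constant}
Suppose that $\deg'\gamma E=\deg'E$ for all $\nu\geq1$, all $C_\nu$-rational $E$ and all $\gamma\in\Gamma_\nu$. Then the generic fibre of $(\cE')^{>0}$ is $C$-rational.
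\end{lemma}
\begin{proof}
This generic fibre $E$ is the unique subspace of least dimension among those of maximal degree. So it is $C_m$-rational. If it is $C_\nu$-rational, then it is stable under $\Gamma_\nu$, by the hypothesis and uniqueness. The ratios of its Pl\"ucker coordinates, in a basis defined over $C$, are then $\Gamma_\nu$-invariant elements of $B_{\dR,x_\nu}$. By Lem. \ref{BdR} they are fixed by $\Aut(\Omega/C_{\nu-1})$. So $E$ is $C_{\nu-1}$-rational, and we conclude by descending induction.
\end{proof}

\subsection{Tangent vectors}

Fix an integer $d_0\geq2\ell+3$ prime to $p$. Let $\cQ$ be the affine space of polynomials of degree at most $d_0$ in $\ell$ variables. For $j\geq0$ and $Q\in\cQ(\Omega)$ put
$$\pi_Q(y)=\pi_Q(z)=p^ju+(\nabla Q)(p^j\xi)\in\Omega^\ell.$$
The fibres of $\pi_Q$ on $W$ are Lagrangian. We fix $j$ in this subsection and the next.

Let $y$ be a point of a stratum $Y$. The pair $(\phi,s)$ is a section over $X$ of the twist of $\tO$ by $\cO(1)$. Let $\cE$ be the pull-back of the relative tangent bundle along this section. It is a subsheaf of $\frg^*\otimes\cO(1)$, and it carries a generically nondegenerate alternating form $\omega$ with values in $\cO(1)$. Let $\sT\subset\cE_\infty\oplus W(\Omega)$ be the tangent space of $\Theta$. A {\it tangent vector} at $y$ is a pair $(v,w)\in H^0(X,\cE)\times W(\Omega)$ with $(v(\infty),w)\in\sT$.

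\begin{prop}\label{tangent}
Let $y$ be defined over $C\supset K'$. Suppose that the coefficients of $Q$ are integral, with residues algebraically independent over the residue field of $C$. Then the tangent vectors $(v,w)$ at $y$ with $d\pi_Q(w)=0$ form a finite dimensional $\Qp$-vector space.
\end{prop}
\begin{proof}
The kernel $\sL$ of $d\pi_Q$ at $z$ is the graph of a symmetric matrix which is generic over $C$. So $\sL$ meets every isotropic subspace of $W$ defined over $C$ in $0$.

Let $\cE_1\subset\cE$ consist of the sections whose value at $\infty$ lies in the projection of $\sT$. Since $\Theta$ is $\bG_K$-stable, the action map $\frg\otimes\cO\to\cE$ lands in $\cE_1$. This map is generically surjective. So every quotient bundle of $\cE_1$ has degree $\geq0$. Let $\sT_1\subset\cE_{1,\infty}\oplus W(\Omega)$ be the preimage of $\sT$. It surjects onto $\cE_{1,\infty}$. By Lem. \ref{strata}(i), every $v$ with $(v,0)\in\sT_1$ lies in the radical $\mathsf R$ of $\omega$ on $\cE_{1,\infty}$.

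Let $\cF\subset\cE_1$ be an isotropic subbundle of rank $i$. The pairing $\cF\otimes\cE_1/\cF^\perp\to\cO(1)$ is generically perfect. Its determinant is a nonzero section of a line bundle of degree at most $i-\deg\cF$, and it vanishes at $\infty$ to order at least $\dim(\cF_\infty\cap\mathsf R)$. Hence
\begin{equation}\label{isotropic}
\deg\cF\leq i-\dim(\cF_\infty\cap\mathsf R).
\end{equation}

Let $\sL'\subset\cE_{1,\infty}$ consist of the $v$ with $(v,w)\in\sT_1$ for some $w\in\sL$. Let $\cE'\subset\cE_1$ consist of the sections with value in $\sL'$ at $\infty$. For any subbundle $\cF\subset\cE_1$ of rank $i$,
\begin{equation}\label{modif}
\deg(\cF\cap\cE')=\deg\cF-i+\dim(\cF_\infty\cap\sL').
\end{equation}
The coefficients of $Q$ define a generic tower with all $x_\nu=\infty$. If $\cF$ is $C_\nu$-rational, the last term of (\ref{modif}) does not change when $Q$ is replaced by $\gamma^{-1}Q$ with $\gamma\in\Gamma_\nu$. Indeed, the first $\nu$ coefficients stay the same and the others stay algebraically independent over $C_\nu$. So Lem. \ref{constant} applies, and the saturation $\cF$ of $(\cE')^{>0}$ in $\cE_1$ is $C$-rational.

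Since $\sL'$ is isotropic, $\omega$ maps $\cE'\otimes\cE'$ to $\cO(1)(-\infty)\cong\cO$. For reasons of slope, $\cF$ is therefore isotropic. The set of $w$ with $(v,w)\in\sT_1$ for some $v\in\cF_\infty$ is then an isotropic subspace of $W$ defined over $C$, so it meets $\sL$ in $0$. Hence $\cF_\infty\cap\sL'\subset\mathsf R$. Now (\ref{isotropic}) and (\ref{modif}) give $\deg(\cE')^{>0}\leq0$, that is, $(\cE')^{>0}=0$.

For a tangent vector as in the statement, $v$ lies in the finite dimensional space $H^0(X,\cE')$. If $v=0$, then $w$ lies in $\sL$ and in the isotropic space $\sT\cap W(\Omega)$, so $w=0$.
\end{proof}

We call $Q$ {\it transversal} at $y_0\in Y$ if there are $\eta>0$ and a neighbourhood $U$ of $(y_0,Q)$ such that
\begin{equation}\label{gapeq}
|y-y'|\notin\{\eta p^{-k}:k\geq0\}
\end{equation}
whenever $y,y'\in Y$, $(y,Q')\in U$ and $\pi_{Q'}(y)=\pi_{Q'}(y')$. This property will serve in place of an implicit function theorem. We call $Q$ {\it generic} if its coefficients lie in $o'$ and have residues algebraically independent over $\kappa$.

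\begin{prop}\label{gap}
At every $y_0\in Y$ there is a transversal polynomial with coefficients algebraic over $\Qp$, and also a transversal generic polynomial.
\end{prop}
\begin{proof}
Let $y_0=(\phi,z)$ and choose $Q_0$ as in Prop. \ref{tangent}. A neighbourhood of $(y_0,Q_0)$ contains $(y_0,Q)$ for all integral $Q$ whose reduction avoids a certain hypersurface. The reductions of integral polynomials of either kind are Zariski dense. So it suffices to show that $Q_0$ is transversal.

The norms of the nonzero tangent vectors in Prop. \ref{tangent} form finitely many cosets of $p^\bbZ$. Choose $\eta_0>0$ outside them. If $Q_0$ is not transversal, there are nets $y_i,y_i'\in Y$, $Q_i$ and $k_i\to\infty$ such that $(y_i,Q_i)\to(y_0,Q_0)$, $\pi_{Q_i}(y_i)=\pi_{Q_i}(y_i')$, and
$$(v_i,w_i)=p^{-k_i}(y_i'-y_i)$$
has norm $\eta_0$. Choose Pl\"ucker vectors $s_i,s_i'$ with norms in $(p^{-1},1]$. Choose $\Phi$ as in \ref{sectstrata} with $\Phi(\phi)\neq0$, and write $\Phi(\phi_i)=g_is_i$ and $\Phi(\phi_i')=g_i's_i'$. The norms of $g_i$ and $g_i'$ are eventually bounded below. From
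$$g_ig_i'\,s_i\wedge s_i'=\Phi(\phi_i)\wedge(\Phi(\phi_i')-\Phi(\phi_i))$$
we see that $p^{-k_i}s_i\wedge s_i'$ is bounded.

Take a limit of all these data by Lem. \ref{limits}. We obtain a pair $(v,w)$ of norm $\eta_0$, and nonzero vectors $s,s'$ of degree $d$ which generically span the Pl\"ucker line of $y_0$. As $y_0$ has degree $d$, they have no zeros, and $s'=as$ with $a\in\Qp^\times$. For each index $\alpha$ we also obtain a limit $t_\alpha$ of the vectors $p^{-k_i}(s_{i,\alpha}s_i'-s_{i,\alpha}'s_i)$.

Let $P$ be a bihomogeneous equation of $\tO$. It vanishes at $(\phi_i',s_{i,\alpha}s_i')$ and at $(\phi_i,s_{i,\alpha}'s_i)$. Subtracting, dividing by $p^{k_i}$ and passing to the limit, we find that $dP$ vanishes on $(v,t_\alpha)$ at the point $(\phi,as_\alpha s)$. Thus $(v,t_\alpha/as_\alpha^2)$ is a regular section of $\cE$ over the set $s_\alpha\neq0$. These sets cover $X$, so $v\in H^0(X,\cE)$. Apply $\theta$ and repeat the computation with the equations of the closure of $\Theta$, and with the equation $\pi_{Q_i}(z_i)=\pi_{Q_i}(z_i')$. This gives $(v(\infty),w)\in\sT$ and $d\pi_{Q_0}(w)=0$, contrary to the choice of $\eta_0$.
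\end{proof}

\subsection{Projections}

\begin{lemma}\label{trdeg}
Every $y\in\Sigma$ is defined over the completed algebraic closure of a field generated over $\Qp$ by $\ell$ elements.
\end{lemma}
\begin{proof}
Choose $Q$ transversal at $y$ with algebraic coefficients. Let $C_1$ be the completed algebraic closure of $\Qp(\pi_Q(y))$, and let $y$ be defined over $C\supset C_1$. The norm of $C\hat\otimes_{C_1}C$ is multiplicative (\cite{Poi}, Cor. 3.14). So its spectrum is connected, by Shilov's idempotent theorem (\cite{Ber}, 7.4). Every point of this spectrum is represented by a pair of embeddings $(1,\gamma)$ with $\gamma\in\Aut(\Omega/C_1)$, and $|y-\gamma y|$ is a continuous function on it. The points $\gamma y$ lie in the stratum of $y$ and in its fibre under $\pi_Q$. So this function omits the values (\ref{gapeq}). As it takes the value $0$, it vanishes identically. Hence $y$ is defined over $C_1$.
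\end{proof}

\begin{prop}\label{projection}
Let $Q$ be generic.
\begin{itemize}
\item[(i)] There is a closed subscheme $Z\subset W_\kappa$ containing the reduction of $p^jz$ for all $(\phi,z)\in\Sigma_j$, such that the map $u+\nabla\bar Q(\xi)$ is finite on $Z_{\kappa'}$.
\item[(ii)] If $y\in\Sigma$ and $C\supset K'$ contains the entries of $\pi_Q(y)$, then $y$ is defined over $C$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By Lem. \ref{trdeg} and Abhyankar's inequality, the reduction of each $p^jz$ lies on a closed subscheme of $W_\kappa$ of dimension at most $\ell$. Reducing into a given closed subscheme is an open condition. By compactness a single $Z$ of dimension at most $\ell$ will do.

Give $u$ weight $d_0-1$ and $\xi$ weight $1$. Let $Z_\infty$ be the cone defined by the leading forms of the ideal of $Z$. It has dimension at most $\ell$. It suffices to show that $u+\nabla\bar Q_{d_0}(\xi)$ vanishes on $Z_\infty$ only at the origin, where $\bar Q_{d_0}$ is the leading form of $\bar Q$. A zero other than the origin has $\xi\neq0$. Since $p\nmid d_0$, vanishing at such a point imposes $\ell$ independent conditions on $\bar Q_{d_0}$. Up to scaling, these points form a variety of dimension less than $\ell$. So for the generic form there is no such zero.

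(ii) It suffices to treat $z$, because $\log\chi=\mu(z)$. Suppose that a coordinate $\zeta$ of $z$ is not in $C$. Then all elements close to $\zeta$ are conjugate to it over $C$. Choose units $T_1,\dots,T_{\ell+1}$ with residues algebraically independent over the residue field of $C$. For large $k$ there are $C$-conjugates $y_i=(\phi_i,z_i)$ of $y$ in which $\zeta$ is replaced by $\zeta+p^kT_i$. Put $z_0=z$. By Lem. \ref{trdeg}, the points $z_0,\dots,z_{\ell+1}$ are defined over a field $C_2$ whose residue field has transcendence degree at most $\ell(\ell+2)$ over $\mathbb F_p$.

These points are distinct and have the same image under $\pi_Q$. So their components $\xi$ are distinct. As $d_0\geq2\ell+3$, gradients of elements of $\cQ$ can be prescribed freely at $\ell+2$ distinct points. The equations $\pi_Q(z_i)=\pi_Q(z_0)$ are therefore $\ell(\ell+1)$ independent affine conditions on $Q$ over $C_2$. Hence the residue field of $C_2(Q)$ has transcendence degree at most $\dim\cQ+\ell$. But it contains the residues of the coefficients of $Q$ and of the $T_i$, which are $\dim\cQ+\ell+1$ independent elements.
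\end{proof}

\subsection{Paths}

\begin{prop}\label{path}
Let $y$ be a point of a stratum $Y$. There are orbits $O_\rho\subset Y$ of $G\times\Aut(\Omega/K')$, for $0\leq\rho\leq1$, with $y\in O_0$ and $p^2\cdot y\in O_1$, which vary continuously in the following sense. Every point of $[0,1]$ has a compact neighbourhood $I$ for which there are
\begin{itemize}
\item[(a)] a compact Hausdorff space $\tilde I$ and an open continuous surjection $\tilde I\to I$ with totally disconnected fibres,
\item[(b)] a continuous map $\tilde I\to Y/\Aut(\Omega/K')$ sending the fibre over each $\rho$ into the image of $O_\rho$.
\end{itemize}
\end{prop}
\begin{proof}
Let $y=(\phi,z)$ be defined over $C\supset K'$, with $|C^\times|=\mathbb R_{>0}$. Let $\bG^{\rm sc}$ be the simply connected cover of the derived group. The Jacobson-Morozov theorem over the function field of $X_C$ gives a cocharacter $h$ of $\bG^{\rm sc}$ with $h(c)\phi=c^2\phi$. It preserves the line of the Pl\"ucker vector $s$. Let $D\ni\infty$ be a finite set of closed points of $X_C$ outside which $h$ is regular.

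{\it Step 1: a family of torsors.} Let $c=(c_x)_{x\in D}$, where $c_x$ is a unit of $B^+_{\dR,x}$. Let $\cG_c$ be the $\bG^{\rm sc}$-torsor on $X$ obtained by extending the trivial torsor on $X\setminus D$ by the frames $h(c_x)$. In such a frame $\phi$ becomes $c_x^{-2}\phi$, and $s$ is multiplied by a unit. To the frame at $\infty$ we attach the point $\theta(c_\infty)^{-2}\cdot z$ of $\Lambda$. If $\cG_c$ is trivial, each trivialisation turns these data into a point of $\Sigma$ with the same $\bbO$, $d$ and $\Theta$ as $y$. The points so obtained form an orbit of $\bG^{\rm sc}(\Qp)$. For $c=1$ this orbit contains $y$. For $c=p^{-1}$ the frame $h(p^{-1})$ is global, and the orbit contains $p^2\cdot y$.

Choose $t_0\in B_1$, defined over $C$, without zeros in $D$. For $x\in D$ choose $t_x\in B_1\setminus0$ vanishing at $x$, and put $\varpi_x=t_x/t_0$. Choose $k\geq1$ such that $h(c_x)$ is integral whenever $c_x\equiv1$ modulo $\varpi_x^k$. Put
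$$c_x=\sum_{0\leq i<k}\varpi_x^i\,\log[1+T_{x,i}]/t_0,$$
where $T=(T_{x,i})$ runs through the perfected open unit polydisc over $C^\flat$. The values $c=1$ and $c=p^{-1}$ are taken at two $C^\flat$-points. In the Berkovich space we join these by the path which runs through the Gauss points of growing polydiscs around the first point, and then through those of shrinking polydiscs around the second.

{\it Step 2: $\cG_c$ is trivial along the path.} Let $T$, with entries in $\Omega^\flat$, represent one of these Gauss points. Order the variables lexicographically in $(x,i)$. Let $C_\nu^\flat$ be the complete algebraically closed field generated over $C^\flat$ by the first $\nu$ of them. If the $\nu$-th variable is $T_{x,i}$, put $x_\nu=x$ and let $\sigma_\nu$ be the value of $\log[1+T_{x,i}]/t_0$ at $x$. A complete algebraically closed field which contains $\log a$ contains all $p$-power roots of $a$. So $\sigma_\nu$ generates $(C_\nu)_x$ over $(C_{\nu-1})_x$. The residue extension is transcendental, so $\sigma_\nu$ is of type 2. We thus have a generic tower. In particular all $c_x$ are units.

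Let $E$ be a $C_\nu$-rational subspace of the generic fibre of the adjoint bundle. Let $w$ be a generator of $\det E$ fixed by $\Aut(\Omega/C_\nu)$. The degree of $E$ in the adjoint bundle of $\cG_c$ is
$$\deg_cE=\sum_{x\notin D}v_x(w)+\sum_{x\in D}v_x(h(c_x)^{-1}w).$$
Suppose that exactly $i$ of the variables belonging to $x$ are among the first $\nu$. We claim that
\begin{equation}\label{genval}
v_x(h(c_x)^{-1}w)=\min\{v_x(h(c')^{-1}w):c'\text{ a unit},\ c'\equiv c_x\bmod\varpi_x^i\}.
\end{equation}
For $i=k$ this follows from the choice of $k$. For $i<k$ write $c_x=a+\varpi_x^ib$, where $a\in B_\dR^+((C_\nu)_x)$ and the residue of $b$ is transcendental over $(C_\nu)_x$. Up to a power of $c'$, the vector $h(c')^{-1}w$ is a polynomial $P(c')$ with coefficients in $B_\dR((C_\nu)_x)$. Both sides of (\ref{genval}) equal the least valuation of a coefficient of $P(a+\varpi_x^i\beta)$, as a polynomial in $\beta$.

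The class of $c_x$ modulo $\varpi_x^i$ is fixed by $\Gamma_\nu$. So (\ref{genval}) verifies the hypothesis of Lem. \ref{constant}, and the positive part $E$ of the adjoint bundle of $\cG_c$ is $C$-rational. Now (\ref{genval}) for $\nu=0$ gives $\deg_cE\leq\deg_1E\leq0$. So $E=0$, and $\cG_c$ is semistable. By \cite{Far}, semistable torsors correspond to the basic elements of the Kottwitz set. For a simply connected semisimple group the only basic element is the trivial one. So $\cG_c$ is trivial.

{\it Step 3: continuity.} By Beauville-Laszlo gluing, Step 1 works in families over the open part of the polydisc where all $c_x$ are units. The locus where the torsor is geometrically trivial is open, and over it the trivialisations form a pro-\'etale $\bG^{\rm sc}(\Qp)$-torsor (\cite{FS}, Thm. III.2.4). These notions do not depend on the ring $R^+$ of a test object ${\rm Spa}(R,R^+)$, so we may work with neighbourhoods in the Berkovich space.

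At a point of the path the monodromy is compact, so it lies in a compact open subgroup $H'$. The quotient of the torsor by $H'$ is \'etale over the base and has a section at this point. Hence it has a section over an affinoid perfectoid neighbourhood $\mathcal M(R)$. This gives a pro-finite-\'etale $H'$-cover $\mathcal M(\tilde R)\to\mathcal M(R)$ over which $\cG_c$ is trivialised. On topological spaces this cover is the quotient map by $H'$. The coordinates of the resulting points of $Y$ are elements of the untilt of $\tilde R$ at $\infty$. We take for $\tilde I$ the pull-back of $\mathcal M(\tilde R)$ to a small piece $I$ of the path.
\end{proof}

\section{Bounded depth and the main result}

Until subsection \ref{sectmain} we fix one of the characters of $Z(\frg)$ which occur in $M^\an$. We only consider subquotients with this infinitesimal character.

\subsection{Modules over Weyl algebras}\label{sectweyl}

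Let $\cW=K[u,\partial]$ be the Weyl algebra of $\bbA^\ell_K$. The group $G$ acts on it, linearly on the $u_i$ and on the $\partial_i$. Let $\tilde\mu:U(\frg_K)\to\cW$ be the infinitesimal left action on the derived algebra, extended to the centre of $\frg_K$ by the scalars given by the infinitesimal character. Let $\mu'$ be the infinitesimal right action of $\frb$.

A character $\lambda$ of $\frb_K$ defines, through the relations $\mu'(\frx)=\lambda(\frx)$, a sheaf $\cD_\lambda$ of twisted differential operators on $\cB_K$. By \cite{BB} we can choose $\lambda$ such that $\Gamma(\cB_K,\cD_\lambda)$ is the central reduction of $U(\frg_K)$ at our character, and quasi-coherent $\cD_\lambda$-modules have no higher cohomology. Let $J\subset\cW$ be spanned by the ideal $I_0\subset K[u]$ of $\bG_0$ and by the elements $\mu'(\frx)-\lambda(\frx)$, $\frx\in\frb$. For a subquotient $N$ put
$$\tilde N=(\cW/\cW J)\otimes_{U(\frg_K)}N.$$
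This is a $\cW$-module with a compatible diagonal action of $G$.

Let $\cW_{n,j}^\circ$ be the $p$-adic completion of the $o'$-algebra generated by the $p^ju_i$ and the $p^{n+j}\partial_i$, and put $\cW_{n,j}=\cW_{n,j}^\circ[1/p]$. For large $n$ the map $\tilde\mu$ extends to $U_{n+2j}^\circ\to\cW_{n,j}^\circ$. Put
$$\cV_{n,j}(N)=(\cW_{n,j}/\cW_{n,j}J)\otimes_{U_{n+2j}}N_{n+2j}.$$
This is a finitely generated $\cW_{n,j}$-module. We norm it by the $\cW^\circ_{n,j}$-lattice generated by $1\otimes N_{n+2j}^\circ$. The group $H$ acts diagonally and isometrically, and $h\in H_{n+2j}$ acts by $\exp\tilde\mu(\log h)$.

\begin{lemma}\label{faithful}
For large $n$ and every finitely generated $U_n$-module $P$ with our infinitesimal character, the map $P\to(\cW_{n,0}/\cW_{n,0}J)\otimes_{U_n}P$ is injective. In particular, $N_n\neq0$ implies $\cV_{n,j}(N)\neq0$ for all $j$.
\end{lemma}
\begin{proof}
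The first claim is a form of the localisation theorem of \cite{AW}, and is proved in \ref{sectloc}. For the second, note that $N\to\cV_{n,0}(N)$ factors through $\cV_{n,j}(N)$.
\end{proof}

\subsection{Finite length at a fixed level}

Fix a sequence of subquotients $N^{(n)}$, indexed by an infinite set of positive integers, and a nonprincipal ultrafilter on this set. Limits in $n$ and the words {\it almost all $n$} refer to this ultrafilter. Fix $j\geq0$ and write $\cV_n=\cV_{n,j}(N^{(n)})$, with lattice $\cV_n^\circ$.

Let $A=K'[u,\xi]\otimes_\Qp\Qp[\frg]$. Its elements are functions on $\Sigma$, with $e^\frx(y)=\chi(\frx)$. For $a\in A$ and large $n$ define an operator $q_n(a)$, linearly in $a$, by
$$q_n(u^\alpha\xi^\beta e^\frx)=u^\alpha(p^n\partial)^\beta\exp(p^n\frx).$$

Let $\cA_n$ be the ring of operators on $\cV_n^\circ$ generated by $\cW_{n,j}^\circ$ and $H_m$, where $m=\lceil2n/3\rceil$. The group $H_m$ acts trivially on $\cW_{n,j}^\circ/p^m$. Its commutators lie in $H_{2m}$, which acts through $1+p^{2m-n-2j}\cW_{n,j}^\circ$. Hence there are integers $\nu_n\to\infty$ such that, for fixed $a,b\in A$,
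\begin{equation}\label{almost}
\begin{gathered}
{[\cA_n,\cA_n]}\subset p^{\nu_n}\cA_n,\qquad q_n(a)\in p^{-O(1)}\cA_n,\\
q_n(ab)-q_n(a)q_n(b)\in p^{\nu_n-O(1)}\cA_n.
\end{gathered}
\end{equation}
So $\|a\|=\lim_n\|q_n(a)\|_{\cV_n}$ is a submultiplicative seminorm on $A$. Let $\hat A$ be the completion, and $\Sigma'$ the set of bounded $K'$-homomorphisms $\hat A\to\Omega$. This set surjects onto the spectrum of $\hat A$.

\begin{lemma}\label{spectrum}
$\Sigma'$ is a closed subset of $\Sigma_j$.
\end{lemma}
\begin{proof}
A point of $\Sigma'$ gives a point $z$ with $|z|\leq p^j$ and a character $\chi$ of $\frg$. For $\frx\in p^{2j}L$ we have $\|\mu_\frx\|\leq p^{-2}$ and $e^\frx=\exp\mu_\frx$ in $\hat A$. So $\chi$ is continuous, satisfies the bound defining $\Sigma_j$, and $\log\chi=\mu(z)$.

By (\ref{almost}), $\|a\|$ can be computed by applying $q_n(a)$ to the generating set $1\otimes(N^{(n)})^\circ_{n+2j}$ only. This shows that the equations of $\Lambda$ vanish in $\hat A$. It also shows that $\|a\|\leq\limsup\|q_n(a)\|_{M_{n+2j}}$ for $a\in\Qp[\frg]$. So Prop. \ref{nilpotent} applies to the character $\frx\mapsto\chi(p^{2j}\frx)$, and $\phi$ is nilpotent. Closedness is clear.
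\end{proof}

Let $Q$ be generic and $\pi=\pi_Q$. The operators $x_i=q_n(\pi_i)$ commute with each other. Together with the $\partial_i'=p^{n+j}\partial_i$ they generate $\cW_{n,j}^\circ$ topologically, and $[\partial_i',x_k]=p^{n+2j}\delta_{ik}$. Let $\cT=K'\langle x_1,\dots,x_\ell\rangle$. It maps to $\hat A$ by $x_i\mapsto\pi_i$.

\begin{prop}\label{bundle}
For almost all $n$ the lattice $\cV_n^\circ$ is finite over $\cT^\circ$, and every $\cW_{n,j}$-subquotient of $\cV_n$ is a finite projective $\cT$-module.
\end{prop}
\begin{proof}
Take $Z$ as in Prop. \ref{projection}(i). Lift generators of its ideal to polynomials $f$ in $p^ju,p^j\xi$ over $o$. By Lem. \ref{spectrum} these have spectral radius less than $1$ in $\hat A$. So for almost all $n$ their reductions act nilpotently on $\cV_n^\circ\otimes_{o'}\kappa'$. This is therefore a finite module over a polynomial ring with support in $Z_{\kappa'}$, and hence it is finite over $\kappa'[x]$. By completeness $\cV_n^\circ$ is finite over $\cT^\circ$. On each subquotient the $\partial_i'$ define a connection, and a finite $\cT$-module with connection is projective.
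\end{proof}

\begin{thm}\label{level}
For every subquotient $N$ and all large $n$, the $U_n$-module $N_n$ has finite length.
\end{thm}
\begin{proof}
Take $j=0$ and the constant sequence $N^{(n)}=N$. The ultrafilter is arbitrary, so Prop. \ref{bundle} holds for all large $n$. Then $\cV_n$ has finite length over $\cW_{n,0}$, bounded by its rank over $\cT$. Let $P\subset N_n$ be a submodule. By Lem. \ref{faithful} for $N_n/P$, it is the preimage of the submodule of $\cV_n$ which it generates. So $N_n$ has finite length.
\end{proof}

\subsection{The support}

From now on we assume that $N^{(n)}_n\neq0$ for all $n$ in our index set.

\begin{dfn}
A point $y\in\Sigma$ belongs to the {\it support} $S$ of the sequence $(N^{(n)})$ if the following holds for every finite set $A_0\subset A$ and every $\eta>0$. For almost all $n$ there is a nonzero $\Omega$-seminorm on $\tilde N^{(n)}\otimes_K\Omega$, with continuous pull-back to $N^{(n)}$, for which the operators $q_n(a)-a(y)$, $a\in A_0$, have norm at most $\eta$.
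\end{dfn}

We call the completion $V$ for such a seminorm a {\it test module} at $y$. It is {\it fine} if $A_0$ is large enough, $\eta$ small enough and $n$ large enough for the purpose at hand. In particular, $\cW$ acts on a fine test module by bounded operators.

The set $S$ does not depend on $j$ or $Q$. It is stable under $\Aut(\Omega/K')$. It is also stable under $G$, because $gq_n(a)g^{-1}=q_n(ga)$ on $\tilde N^{(n)}\otimes\Omega$. This is where we use that the subquotients are $G$-modules and not merely $H$-modules.

\begin{lemma}\label{test}
Let $y\in S$, and let $V$ be a fine test module at $y$.
\begin{itemize}
\item[(i)] Let $i\in\bbZ$. Suppose that $|\mu_\frx(z)|\leq1$ for $\frx\in p^i\frg_o$ and $|\chi(\frx)-1|\leq p^{-2}$ for $\frx\in p^iL$. Then $N^{(n)}\to V$ extends to a nonzero $U_{n+i}$-linear map $N^{(n)}_{n+i}\to V$.
\item[(ii)] If $y\in\Sigma_j$, then $\tilde N^{(n)}\to V$ extends to a continuous $\cW_{n,j}$-linear map $\cV_n\to V$. Moreover $y\in\Sigma'$.
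\end{itemize}
\end{lemma}
\begin{proof}
(i) The lattice $p^{n+i}\frg_o$ acts on $V$ through $\tilde\mu$ with norm at most $1$. So $V$ is a $U_{n+i}$-module. Let $\frx$ run through a basis of $p^iL$ and put $h=\exp(p^n\frx)$. Then $\|h-1\|\leq p^{-2}$ on $V$, so $h$ is the exponential of the operator $\lim_kp^{-k}(h^{p^k}-1)$. By continuity of $N^{(n)}\to V$, this operator agrees with $\tilde\mu(p^n\frx)$ on the image of $N^{(n)}$. Hence $N^{(n)}\to V$ intertwines $h$ with its image in $U_{n+i}$. These elements $h$ generate a dense subalgebra of $D(H_{n+i},K)$, so the map is linear over that algebra. It is nonzero because $N^{(n)}$ generates $\tilde N^{(n)}$ over $\cW$.

(ii) The $p^ju_i$ and $p^{n+j}\partial_i$ have norm at most $1$ on $V$, and (i) applies with $i=2j$. This gives the map. Suppose that $|a(y)|>\|a\|$ for some $a\in A$. For almost all $n$, the powers of $q_n(a)/a(y)$ then tend to zero on the image of $\cV_n$. On a fine test module this operator is an isometry, which is a contradiction.
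\end{proof}

\subsection{Continuity of the support}

We keep $j$ and the generic polynomial $Q$. Let $R$ be either $\Omega$ or a connected reduced affinoid $K'$-algebra with its supremum norm, and let $c\in(R^\circ)^\ell$. Put $\hat A_R=\hat A\hat\otimes_\cT R$, where $x\mapsto c$. For an integer $r\geq0$ put
$$\cT_{R,r}=R\langle p^{-r}(x-c)\rangle,\qquad\cV_{n,R,r}=\cT_{R,r}\otimes_\cT\cV_n,$$
the latter with the tensor product norm. For large $n$, the space $\cT_{R,r}\hat\otimes_\cT\cW_{n,j}$ is the completed Weyl algebra over $R$ on the generators $p^{-r}(x_i-c_i)$ and $\partial_i'$. The group $H_m$ acts on it, trivially modulo $p^{m-r}$. The module $\cV_{n,R,r}$ is the completed base change of $\cV_n$ to this algebra. So the operators $q_n(a)$, $a\in A\otimes R$, act on $\cV_{n,R,r}$. For fixed $r$, (\ref{almost}) remains true for the correspondingly enlarged ring $\cA_n$.

The norm of $a\in A\otimes R$ in $\hat A_R$ is the infimum of $\max\|a_i\||r_i|$ over all expressions
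\begin{equation}\label{expression}
a=\textstyle\sum a_i\otimes r_i+\sum(\pi_k-c_k)b_k,\qquad b_k\in A\otimes R.
\end{equation}
From (\ref{almost}) we therefore get
\begin{equation}\label{bound}
\limsup_{r\to\infty}\ \lim_n\|q_n(a)\|_{\cV_{n,R,r}}\leq\|a\|_{\hat A_R}.
\end{equation}

We call $\be\in A\otimes R$ an {\it approximate idempotent} over $c$ if $\|\be^2-\be\|<1$ in $\hat A_R$. Choose $\gamma$ with $\|\be^2-\be\|<\gamma<1$. For large $r$ and almost all $n$, the operator $\varepsilon=q_n(\be)$ satisfies $\|\varepsilon^2-\varepsilon\|\leq\gamma$. The $(t^2-t)$-adic completion of $\bbZ[t]$ is $\bbZ[[t]]\times\bbZ[[t-1]]$. It acts through $t\mapsto\varepsilon$ by operators of norm at most $\max(1,\|\varepsilon\|)$. We obtain a decomposition
$$\cV_{n,R,r}=\cV^0\oplus\cV^1$$
such that, with constants independent of $r$, $n$ and $k\geq0$,
\begin{equation}\label{powers}
\|\varepsilon^k\|_{\cV^0}=O(\gamma^k),\qquad\|(1-\varepsilon)^k\|_{\cV^1}=O(\gamma^k),\qquad\|\varepsilon^{-k}\|_{\cV^1}=O(1).
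\end{equation}

\begin{lemma}\label{rank}
For almost all $n$ both summands are stable under $\cA_n$. The rank of the projective $\cT_{R,r}$-module $\cV^1$ is constant. It does not change if $r$ is increased, or under a specialisation $R\to\Omega$.
\end{lemma}
\begin{proof}
The summand $\cV^0$ is the set of $v$ with $\varepsilon^kv\to0$. For $b\in\cA_n$ we have
$$\varepsilon^kb=\sum_i\binom ki\,{\rm ad}(\varepsilon)^i(b)\,\varepsilon^{k-i},$$
and ${\rm ad}(\varepsilon)^i(b)\in p^i\cA_n$ by (\ref{almost}). So $\cV^0$ is stable under $b$. The same argument with $1-\varepsilon$ treats $\cV^1$. In particular both summands are $\cT_{R,r}$-modules, and they are projective by Prop. \ref{bundle}. The spectrum of $\cT_{R,r}$ is connected, and the base change maps respect the two summands.
\end{proof}

We call $\be$ {\it occupied} if this rank is positive for almost all $n$.

Now let $R=\Omega$. A point of the spectrum of $\hat A_\Omega$ gives a homomorphism on $\hat A$ whose values generate a small extension of a field $C\supset K'(c)$. We embed this extension into $\Omega$ over $C$. By Lem. \ref{spectrum} and Prop. \ref{projection}(ii), the values lie in $C$. So the spectrum of $\hat A_\Omega$ is the set $\Sigma'_c=\Sigma'\cap\pi^{-1}(c)$, with the topology of pointwise convergence on $A$. It is compact and totally disconnected. By Shilov's idempotent theorem, each of its open and closed subsets is defined by an idempotent of $\hat A_\Omega$. Every close approximation to this idempotent in $A\otimes\Omega$ is an approximate idempotent. It is clear from the definition that $S\cap\Sigma_c'$ is closed in this spectrum.

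\begin{lemma}\label{occupied}
An approximate idempotent $\be\in A\otimes\Omega$ over $c$ is occupied if and only if $|\be(y)-1|<1$ for some $y\in S\cap\Sigma_c'$.
\end{lemma}
\begin{proof}
Suppose that $y$ exists. Fix a large $r$ and take a fine test module $V$ at $y$. The operators $x_i-c_i$ have norm at most $p^{-r}$ on $V$. So Lem. \ref{test} gives a continuous map $\cV_{n,\Omega,r}\to V$ with dense image. It commutes with $\varepsilon$, because $\tilde N^{(n)}\otimes\Omega$ has dense image in $\cV_{n,\Omega,r}$. As $\|\varepsilon-1\|_V<1$, it kills $\cV^0$. So $\cV^1\neq0$.

Conversely let $\be$ be occupied. Taking operator norms on $\cV^1$ in the left side of (\ref{bound}) defines a nonzero bounded submultiplicative seminorm $\|\cdot\|_\be$ on $\hat A_\Omega$. Its spectrum is not empty, so it contains some $y\in\Sigma_c'$. By (\ref{powers}) we have $|\be(y)-1|<1$. It remains to see that $y\in S$.

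Given $A_0$ and $\eta=p^{-k}$, let $b_1,\dots,b_t$ be the elements $p^{-k}(a-a(y))$, $a\in A_0$. Choose an open and closed neighbourhood of $y$ in $\Sigma_c'$ on which all $|b_i|<1$. Approximating its idempotent, we find an approximate idempotent $\be'$ with $|\be'(y)|=1$ such that all $\be'b_i$ are topologically nilpotent in $\hat A_\Omega$. It is occupied, since otherwise (\ref{powers}) would make it topologically nilpotent for $\|\cdot\|_\be$.

Let $\cV'$ be the summand $\cV^1$ belonging to $\be'$, with unit ball $\cV'^\circ$. By (\ref{bound}) and (\ref{powers}) there is $l\geq1$ such that, for large $r$ and almost all $n$, all $q_n(b_i)^l$ preserve $\cV'^\circ$. By (\ref{almost}), the bounded lattice
$$\sum_{0\leq\alpha_i<l}q_n(b_1)^{\alpha_1}\cdots q_n(b_t)^{\alpha_t}\,\cV'^\circ$$
is then stable under every $q_n(b_i)$ for almost all $n$. Pull back its gauge along the equivariant map $\tilde N^{(n)}\otimes\Omega\to\cV'$, which has dense image. This is a seminorm as required.
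\end{proof}

\begin{prop}\label{continuity}
The support $S$ is closed and not empty. For every $j$ and every generic $Q$, the function
$$\delta(y)=\min\{|y-y'|:\ y'\in S\cap\Sigma_j,\ \pi(y')=\pi(y)\}$$
is well defined and continuous on $\Sigma_j$.
\end{prop}
\begin{proof}
The idempotent $1$ is occupied by Lem. \ref{faithful}. So $S\cap\Sigma_j$ meets every fibre of $\pi$ over the unit polydisc. Recall also that $S\cap\Sigma_j\subset\Sigma'$.

We first spread out an approximate idempotent $\be\in A\otimes\Omega$ over a point $c_0$. Choose an expression (\ref{expression}) of $\be^2-\be$ with all $\|a_i\||r_i|<1$. Let $\tau_0$ be the finite tuple of elements of $\Omega$ occurring in $\be$ and in this expression. Replace $(c_0,\tau_0)$ by variables $(c,\tau)$. The identity then holds up to a finite sum of terms $a'\otimes P(c,\tau)$, where $P$ is a polynomial over $K'$ with $P(c_0,\tau_0)=0$. So $\be(\tau)$ is an approximate idempotent over a small connected affinoid neighbourhood of $(c_0,\tau_0)$ in the region $|c|\leq1$. By Lem. \ref{rank}, its specialisations are either all occupied or all unoccupied.

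Let $y_0\in\Sigma'\setminus S$. By Lem. \ref{occupied} there is an unoccupied $\be$ over $\pi(y_0)$ with $|\be(y_0)-1|<1$. For $(y,\tau)$ near $(y_0,\tau_0)$ with $y\in\Sigma_j$, the element $\be(\tau)$ is unoccupied over $\pi(y)$ and $|\be(\tau)(y)-1|<1$. So $y\notin S$. The projection which forgets $\tau$ is open, so $S\cap\Sigma_j$ is closed. As $j$ is arbitrary, $S$ is closed. By compactness, the minimum defining $\delta$ is attained and $\delta$ is lower semicontinuous.

Finally let $y_0\in\Sigma_j$ and $\delta(y_0)<\eta$. There is an occupied $\be$ over $\pi(y_0)$ such that $|\be(y')|<1$ for all $y'\in\Sigma'_{\pi(y_0)}$ with $|y_0-y'|\geq\eta$. Consider the triples $(y,\tau,y')$ with $y\in\Sigma_j$, $\tau$ in a large closed polydisc, and
$$y'\in\Sigma',\qquad\pi(y')=\pi(y),\qquad|\be(\tau)(y')|\geq1,\qquad|y-y'|\geq\eta.$$
They form a compact set. Its image under $(y,\tau,y')\mapsto(y,\tau)$ is closed and misses $(y_0,\tau_0)$. For $(y,\tau)$ near this point, $\be(\tau)$ is occupied over $\pi(y)$, so Lem. \ref{occupied} gives $\delta(y)<\eta$. Forgetting $\tau$, we see that $\delta$ is upper semicontinuous.
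\end{proof}

\subsection{The main result}\label{sectmain}

We now come to the theorem announced in the introduction. Length refers to chains of closed $G$-stable subspaces.

\begin{thm}\label{main}
Let $\bG$ be a connected reductive group over $\Qp$, and let $\Pi$ be an admissible Banach representation of $G=\bG(\Qp)$ over a finite extension of $\Qp$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Pi^\an$ is killed by an ideal of finite codimension in $Z(\frg)$.
\item[(ii)] $\Pi^\an$ has finite length.
\end{itemize}
If they hold, then $\Pi$ has finite length. In particular, $\Pi$ and $\Pi^\an$ have finite length whenever $\Pi^\an$ has an infinitesimal character.
\end{thm}

The representations in the next statement are admissible, and the cited papers show that they have an infinitesimal character. So we obtain

\begin{cor}
The following Banach representations and their spaces of locally analytic vectors have finite length:
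\begin{itemize}
\item[(i)] the candidates of \cite{CEGGPS} for the $p$-adic local Langlands correspondence for $\GL_n(F)$, for any $n$ and $F$ to which their construction applies (see \cite{DPS1});
\item[(ii)] the Hecke eigenspaces in the completed cohomology of definite unitary groups, of Shimura curves and of compact unitary Shimura varieties which are treated in \cite{DPS1};
\item[(iii)] the Hecke eigenspaces in the completed cohomology of $\GL_n$ over CM fields which are treated in \cite{IM}.
\end{itemize}
\end{cor}

To prove the theorem, assume (i) and return to the setting of the preceding subsections.

\begin{prop}\label{scaling}
Let $Y$ be a stratum such that $S\cap Y$ is open in $S$. Then $p^2\cdot(S\cap Y)\subset S\cap Y$.
\end{prop}
\begin{proof}
Let $y\in S\cap Y$, and take the orbits $O_\rho$ of Prop. \ref{path}. Each of them lies in $S$ or is disjoint from $S$. The set of $\rho$ with $O_\rho\subset S$ contains $0$. It is closed, because $S$ is closed and the spaces $\tilde I$ are compact. It remains to show that it is open.

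Let $\rho_0$ belong to it. Choose $\tilde\rho_0\in\tilde I$ above $\rho_0$, and let $y_0\in S\cap Y$ represent its image. Choose $j$ such that $y_0$ is interior to $\Sigma_j$, and a generic $Q$ transversal at $y_0$ (Prop. \ref{gap}). Let $\delta$ be the corresponding function.

The set $(S\setminus Y)\cap\Sigma_j$ is closed and compact, and does not contain $y_0$. By Lem. \ref{limits}, its points have distance bounded below from all points of some neighbourhood $U\subset\Sigma_j$ of $y_0$. So wherever $\delta$ is small on $U$, the minimum defining it is attained in $Y$. After shrinking $U$, transversality gives $\eta>0$ such that $\delta$ takes none of the values $\eta p^{-k}$, $k\geq0$, on $U\cap Y$.

The map $\tilde I\to I$ is proper with totally disconnected fibres. So there are a compact interval $I'$, which is a neighbourhood of $\rho_0$ in $[0,1]$, and an open and closed subset $\tilde I'\ni\tilde\rho_0$ of its preimage which maps into $U$. For every $k$, the subset of $\tilde I'$ where $\delta<\eta p^{-k}$ contains $\tilde\rho_0$. It is open and closed by Prop. \ref{continuity}. Its image in $I'$ is open, closed and nonempty, hence all of $I'$. By compactness, every fibre of $\tilde I'\to I'$ contains a zero of $\delta$. So $O_\rho\subset S$ for all $\rho\in I'$.
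\end{proof}

\begin{thm}\label{depth}
The nonzero subquotients of $M^\an$ have bounded depth.
\end{thm}
\begin{proof}
As $\bG$ is connected, $Z(\frg)$ commutes with $G$. So every nonzero subquotient has a nonzero quotient with an infinitesimal character, and the depth of this quotient is at least as large. Only finitely many infinitesimal characters occur. If the theorem fails, there are therefore infinitely many $n$ admitting a subquotient $N^{(n)}$, with a fixed infinitesimal character, such that
$$N^{(n)}_n\neq0,\qquad N^{(n)}_{n-1}=0.$$
The support $S$ of this sequence is not empty (Prop. \ref{continuity}). By Lem. \ref{strata}(ii) and Prop. \ref{scaling}, there is a point $y$ with $p^{2k}\cdot y\in S$ for all $k\geq0$. For large $k$, the point $p^{2k}\cdot y$ satisfies the hypotheses of Lem. \ref{test}(i) with $i=-1$. Hence $N^{(n)}_{n-1}\neq0$ for almost all $n$, a contradiction.
\end{proof}

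\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). The module $M^\an$ has a finite filtration whose graded pieces have infinitesimal characters. By Thm. \ref{level} and Thm. \ref{depth}, we can choose $n$ such that $M_n$ has finite length over $U_n$ and $N_n\neq0$ for every nonzero subquotient $N$. The exact functor $N\mapsto N_n$ then turns a strict chain of coadmissible $G$-submodules of $M^\an$ into a strict chain of submodules of $M_n$. This proves (ii).

Every closed subrepresentation of $\Pi$ is admissible, and so is the closure of its locally analytic vectors (\cite{ST}, Thm. 7.1). Hence the length of $\Pi$ is at most that of $\Pi^\an$.

Finally, endomorphisms of irreducible admissible locally analytic representations are algebraic over $K$ (\cite{DS}). Since $Z(\frg)$ is finitely generated, (ii) implies (i).
\end{proof}

\appendix

\section{Invariant periods and affinoid localisation}

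\subsection{Invariants in $B_\dR$}

The following is a version for fields of the Poincar\'e lemma of $p$-adic Hodge theory. We prove it with Tate's normalised trace.

\begin{lemma}\label{BdR}
Let $x$ be a closed point of $X_C$, and let $\sigma\in\Omega_x$ define a point of type 2 over $C_x$. Let $F$ be the completion of $C_x(\sigma)$. Then every element of $B_{\dR,x}$ fixed by $\Aut(\Omega_x/F)$ lies in $B_\dR(C_x)$.
\end{lemma}
\begin{proof}
We drop $x$ from the notation. After an affine change of variable, $\sigma$ is the Gauss point. Let $b\in B_\dR^+(\Omega)$ be invariant, so that $\theta(b)\in F$. It suffices to show that $\theta(b)\in C$. For then we may subtract a lift in $B_\dR^+(C)$, divide by a uniformiser of this ring, and repeat.

The completion $F_\infty$ of $F(\sigma^{1/p^\infty})$ is perfectoid. It has the orthonormal basis $\sigma^a$, $a\in\bbZ[1/p]\cap[0,1)$, over $F$. Let ${\rm pr}:F_\infty\to F$ be the coefficient of $\sigma^0$. Let $\epsilon$ be a compatible system of primitive $p$-power roots of unity, and let $\gamma\in\Aut(\Omega/F)$ multiply $\sigma^\flat$ by $\epsilon$. For $f\in F$ choose a lift $\tilde f\in B_\dR^+(F_\infty)$ and put
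$$\Delta f={\rm pr}\,\theta\big((\gamma\tilde f-\tilde f)/([\epsilon]-1)\big).$$
Since ${\rm pr}\circ\gamma={\rm pr}$, this does not depend on the lift. The map $\Delta$ is a $C$-linear derivation of $F$. It is bounded, as one sees by lifting integral elements to Witt vectors. The lift $[\sigma^\flat]$ gives $\Delta\sigma=\sigma$. So $\Delta=\sigma\,d/d\sigma$. By Ax-Sen-Tate, $b$ is congruent to an element of $B_\dR^+(F_\infty)$ modulo $(\ker\theta)^2$. Hence $\Delta\theta(b)=0$.

It remains to recall why $\ker\Delta=C$. Let $F_k$ be the completion of $C(\sigma^{p^k})$. Then $F=\bigoplus_{0\leq i<p^k}\sigma^iF_k$, and $\Delta$ acts on $\sigma^iF_k$ as $i$ plus an operator of norm at most $p^{-k}$. So $\ker\Delta\subset\bigcap_kF_k$. Hence the field $\ker\Delta$ has the same residue field and value group as $C$. On the other hand, the distance from any $f\in F$ to $C$ is attained. For a rational function it is attained at its value at a $C$-point with sufficiently general residue, and the general case follows by approximation. Together these facts give $\ker\Delta=C$.
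\end{proof}

\subsection{Proof of Lemma \ref{faithful}}\label{sectloc}

The first step is the argument of \cite{NH} and \cite{AW}, \S\S5--6. We recall it to make clear that it needs no condition on $p$.

Let $\cD^\circ\subset\cD_\lambda$ be the sheaf of rings on $\cB$ generated by $\cO_\cB$ and $p^n\frg_o$. For large $n$ its graded ring is the symmetric algebra of the tangent sheaf. Let $\hat\cD$ be its $p$-adic completion with $p$ inverted. Fix an ample line bundle $\cO(1)$ on $\cB$.

The moment map of $T^*\cB$ is projective. So the cohomology groups of $\cD^\circ\otimes\cO(-i)$ are finitely generated over $U(p^n\frg_o)$. By the choice of $\lambda$, the higher ones are torsion, and hence killed by a power of $p$. The same holds for the cokernel of $U(p^n\frg_o)\to\Gamma(\cB,\cD^\circ)$. Completing a \v Cech complex, we see that the sheaves $\hat\cD\otimes\cO(-i)$ are acyclic, and that $\Gamma(\hat\cD)$ is the central reduction of $U_n$.

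Consider a coherent $\hat\cD$-module with a coherent lattice. Serre's theorems, applied to the reduction of this lattice on $T^*\cB_\kappa$, show that the module is a quotient of a finite sum of sheaves $\hat\cD\otimes\cO(-i)$. By descending induction on the cohomological degree, all such modules are acyclic. A finite presentation of $P$ now gives $P=\Gamma(\hat\cD\otimes_{U_n}P)$. Thus $P$ injects into $\bigoplus_w\hat\cD(\cB_w)\otimes_{U_n}P$, where the $\cB_w$ are the Weyl translates of the big cell.

It therefore suffices to construct, for each $w$, a right $U_n$-linear map
$$\cW_{n,0}/\cW_{n,0}J\longrightarrow\hat\cD(\cB_w),\qquad1\longmapsto1.$$
Using a bounded $K$-linear retraction $K'\to K$, we may work over $K$. Put $\cW^\circ=o[u,p^n\partial]$ and $I_0^\circ=I_0\cap o[u]$. Let $\cD^\circ(\bG_0)=\cO(\bG_0)\otimes U(p^n{\rm Lie}\,\bG_0)$ be the corresponding ring of differential operators on $\bG_0$.

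The transfer module $\cW^\circ/\cW^\circ I_0^\circ$ is a right $\cD^\circ(\bG_0)$-module. This structure is compatible with right multiplication through $\tilde\mu$ and $\mu'$, because $\bbA^\ell$ and $\bG_0$ have bi-invariant volume forms. Filter the transfer module by the order in the normal direction. The graded pieces are induced from the symmetric powers of the normal bundle of the smooth affine scheme $\bG_0$, so they are projective. Hence the lowest piece $\cD^\circ(\bG_0)$ is a direct summand.

Project onto this summand, and restrict the coefficients in $\cO(\bG_0)$ along a section $\cB_w\to\bG_0$. This gives a right $U(p^n\frg_o)$-linear map $\cW^\circ\to\cD^\circ(\cB_w)$ sending $1$ to $1$. After inverting $p$ it kills $\cW J$, by the definition of $\cD_\lambda$. Its completion is the required map.\qed

\end{document}
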